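\documentclass[10pt]{article}
\usepackage{palatino,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Area Laws Imply Efficient PEPS for Free Fermions\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Projected entangled pair states (PEPS) are motivated by the area law for entanglement. In two or more dimensions, however, an area law does not guarantee that a state is close to a PEPS of small bond dimension. We show that for free fermions it does. Every pure fermionic Gaussian state on a $d$-dimensional grid of side $L$ that obeys an area law for some R\'enyi entropy of order below one is within $\eps$ of a PEPS with bond dimension polynomial in $L$ and $1/\eps$. No Hamiltonian, gap or translation invariance is assumed. The proof uses only correlations between well separated regions. It therefore gives the same bound for Fermi surfaces in every dimension, and with high probability for the Anderson model at any disorder and Fermi energy. For an arbitrary local quadratic Hamiltonian with an inverse polynomial gap we obtain the slightly weaker bound $L^{O(\log\log L)}\eps^{-O(1)}$.
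\end{abstract}

\section{Introduction}

The ground states of local lattice models tend to carry little entanglement. Tensor networks are designed to describe states that carry little entanglement. It is tempting to conclude that the second kind of state approximates the first, and on a chain this is a theorem: a bound on a R\'enyi entropy of order below one yields a matrix product state of polynomial size~\cite{VC}. In higher dimensions the inference is false. Ge and Eisert~\cite{GE} showed that there are states which obey an area law for all R\'enyi entropies and are far from every efficiently described state.

Positive results must therefore use more structure. A constant spectral gap is enough in two dimensions~\cite{OAI}. Without a gap, the natural test case is that of free fermions, which includes semimetals, disordered conductors, and metals, whose entropy exceeds the area law by a logarithm~\cite{Wolf,GK}. Mortier, Schuch, Verstraete and Haegeman~\cite{MSVH} found numerical evidence that PEPS describe Fermi surfaces efficiently. Wavelet circuits for particular critical models were analyzed in~\cite{Haeg}. The closest earlier work is that of Cirac and Trivedi~\cite{CT}. They construct PEPS of polynomial bond dimension for several two-dimensional states, including the half-filled nearest-neighbor model and a Chern insulator. It is also known that restricting to Gaussian tensors can destroy efficiency, even on a chain~\cite{FC}.

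To our knowledge, these works leave open whether the area law by itself suffices for Gaussian states. They also leave open whether three-dimensional metals, clean or disordered, have efficient PEPS. We answer both questions affirmatively.

Our starting point is an idea from the fast Slepian transform of Karnik, Zhu, Wakin, Romberg and Davenport~\cite{FST}. They write the prolate matrix, which is the correlation matrix of a one-dimensional Fermi sea, as a projection that is cheap to apply plus a correction of low numerical rank. The rank bound comes from a Lyapunov equation, and it implies that only a few eigenvalues are far from both $0$ and $1$. We make such a decomposition at every length scale, with a shallow circuit in place of the Fourier transform. The correction then involves few modes whose occupation is uncertain, and only these need to be passed to the next scale. Equations of Lyapunov type verify our hypothesis in the examples.

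\subsection{Slater determinants and PEPS}

Let $\Lambda=\{0,\dots,L-1\}^d$, with $d\ge2$, $L\ge2$, and open or periodic boundary conditions. Distances are measured in the sup metric, and a \emph{box} is a product of intervals. Each site carries $m$ orbitals, so the one-particle space is $\cH=\ell^2(\Lambda;\mathbb C^m)$. We write $1_X$ for the projection onto the sites in $X$. For a matrix $M$, $\|M\|$ is the operator norm, $\|M\|_p^p$ is the sum of the $p$-th powers of the singular values, and $\Gamma(M)=\bigoplus_k\wedge^kM$ is the induced operator on Fock space. For an orthogonal projection $P$, we let $\Psi_P$ be the normalized Slater determinant that fills the range of $P$.

\begin{definition}
A fermionic PEPS of bond dimension $D$ assigns to each edge of $\Lambda$ a $\mathbb Z_2$-graded space of dimension at most $D$. It assigns to each site a tensor of definite parity, with one leg for each incident edge and one leg in the Fock space of the site. The edges are contracted with the graded sign rule~\cite{KSVC,BWHV}. For $0<\eps\le\frac12$, $D(\Psi,\eps)$ denotes the least bond dimension of a PEPS $\widetilde\Psi$ with $\|\Psi-\widetilde\Psi\|\le\eps$.
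\end{definition}

Graded contraction does not depend on the order in which it is performed. Thus bonds may cross, tensors at one site may be merged, and a bond between distant sites may be drawn along any path. The dimensions of bonds that share an edge multiply.

We will use the following bound on Zolotarev numbers, in the form established in the appendix of~\cite{FST} (see also~\cite{BT}).

\begin{lemma}\label{lem:adi}
Let $0<\Delta<1$, $0<\delta\le1$ and $k=\lceil\pi^{-2}\log(4/\Delta)\log(4/\delta)\rceil$. There are $t_1,\dots,t_k>0$ such that $\phi(x)=\prod_l\frac{x-t_l}{x+t_l}$ satisfies $|\phi(x)|^2\le\delta$ on $[\Delta,1]$.
\end{lemma}

\subsection{The area law, the Fermi sea, and local Hamiltonians}

\begin{definition}
For an integer $R\ge1$, a pair $X,Y\subset\Lambda$ is $R$-separated if $X$ is a box with at most $R$ sites per side and $\dist(X,Y)\ge R$.
\end{definition}

Our main result says that an area law for separated pairs is enough.

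\begin{thm}\label{thm:main}
Let $0<p<2$ and $s\ge1$. Suppose that the projection $P$ satisfies
\begin{equation}\label{eq:far}
\|1_XP1_Y\|_p^p\le s\,(R^{d-1}+\log L)
\end{equation}
for every $R$ and every $R$-separated pair. Then $D(\Psi_P,\eps)\le L^{Cs}\eps^{-C}$, where $C$ depends only on $d$, $m$ and $p$.
\end{thm}

The first consequence extends the theorem of~\cite{VC} to Gaussian states in all dimensions. By~\cite{GE}, the Gaussian hypothesis cannot simply be dropped. Let $S_\alpha(X)$ be the R\'enyi entropy of order $\alpha$ of the reduced state on $X$.

\begin{cor}\label{cor:area}
Let $0<\alpha<1$ and $s\ge1$. Let $\Psi$ be a pure fermionic Gaussian state, possibly with pairing, such that $S_\alpha(X)\le sR^{d-1}$ for every $R$ and every box $X$ with at most $R$ sites per side. Then $D(\Psi,\eps)\le L^{Cs}\eps^{-C}$, where $C$ depends only on $d$, $m$ and $\alpha$.
\end{cor}

A Fermi sea violates the hypothesis of Corollary~\ref{cor:area}, because each of the $\log R$ length scales contributes to the entropy of a box. Separation removes the short scales, so Theorem~\ref{thm:main} still applies. If $P$ is translation invariant on the torus, with $m\times m$ symbol $\widehat P(k)$ for $k\in(\mathbb Z/L)^d$, put
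\[
\cV=L^{1-d}\max_i\sum_k\|\widehat P(k+e_i)-\widehat P(k)\|_1 .
\]
For a single band, $\cV$ measures the area of the Fermi surface.

\begin{cor}\label{cor:fermi}
Every translation invariant projection satisfies $D(\Psi_P,\eps)\le L^{C(1+\cV)}\eps^{-C}$, with $C=C(d,m)$. In particular, the negative spectral projection of any fixed translation invariant Hamiltonian of finite range satisfies $D(\Psi_P,\eps)\le(L/\eps)^{O(1)}$.
\end{cor}

No smoothness, curvature or nesting of the Fermi surface is required. We next give up translation invariance. A Hermitian matrix on $\cH$ is \emph{local} if it couples only equal or adjacent sites. The following result does not assume localization.

\begin{cor}\label{cor:anderson}
Let $h=h_0+V$, where $h_0$ is local with $\|h_0\|\le1$, and $V$ is diagonal with independent entries of a common bounded density $\rho$. Fix $E\in\mathbb R$ and let $P=1_{(-\infty,E)}(h)$. With probability at least $1-1/L$, we have $D(\Psi_P,\eps)\le(L/\eps)^C$ for all $\eps$, where $C$ depends only on $d$, $m$ and $\|\rho\|_\infty$.
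\end{cor}

Finally, we make no assumption other than a gap, which may close as $L$ grows.

\begin{cor}\label{cor:gap}
Let $h$ be local, with $\|h\|\le1$ and no eigenvalue in $(-\Delta,\Delta)$, where $0<\Delta\le1/20$. Then $P=1_{(-\infty,0)}(h)$ satisfies
\[
D(\Psi_P,\eps)\le(L/\eps)^C\,\Delta^{-C\log\log(1/\Delta)},\qquad C=C(d,m).
\]
\end{cor}

For $\Delta=L^{-O(1)}$ this is $L^{O(\log\log L)}\eps^{-O(1)}$, whereas rational approximation alone gives $\exp(O(\log L\log(L/\eps)))$. Corollary~\ref{cor:gap} falls short of a polynomial bound in this regime, and we do not know whether the $\log\log$ can be removed. All of our results concern the existence of a PEPS, and none asserts that it can be contracted efficiently.

\subsection{The network}

\subsubsection*{A low rank correction at each scale}
We prepare the state from coarse scales to fine ones, as in entanglement renormalization~\cite{Vidal}. At scale $R$ the state differs from a product state by a correction of numerical rank about $R^{d-1}$ per cube of side $R$. Gates acting on a bounded number of cubes lead from one scale to the next. To find these gates we use a version of the doubling device of~\cite{ANW}.

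\subsubsection*{Dilution of a dense gate}
The main obstacle is that the gates are dense. A Gaussian gate on $R^{d-1}$ modes has about $R^{2d-2}$ parameters, while a Gaussian network in the cube with $\chi$ modes per bond has $O(R^d\chi^2)$. For $d\ge3$, $\chi$ would have to be a power of $R$. Instead, we use beam splitters to spread the excitations over many weakly occupied copies of the modes. We apply the entire gate to each copy at a single site, and then recombine the copies. A similar splitting is used for optical teleportation in~\cite{AR}. Here the point is geometric. Dividing a cube into $B$ parts multiplies the cross-section by $B^{-(d-1)/d}$, and it multiplies our bound on the R\'enyi entropy by $B^{-\alpha}$, which is smaller when $\alpha$ is close to one.

\subsubsection*{Sharing the edges}
Each scale needs only about one line of the grid in every $\log L$. Different scales can therefore be drawn on different lines, in the spirit of~\cite{BKE}.

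\subsection{Applications}

{\bf $i.$ Energy densities.} Fix a translation invariant quadratic Hamiltonian of finite range that conserves particle number, and apply Corollary~\ref{cor:fermi} with $\eps=1/L$. Drawing the wrap-around bonds back through the box at most squares the bond dimension. Tiling $\mathbb Z^d$ with the normalized result gives a periodic PEPS whose energy density is within $O(1/L)$ of the minimum, since changing the boundary conditions changes the energy by $O(L^{d-1})$. Hence the optimal error at bond dimension $D$ is $O(D^{-c})$ for some $c>0$, in every dimension. A power law of this form was observed numerically for $d=2$ in~\cite{MSVH}.

\smallskip
{\bf $ii.$ The cost of a metal.} Polynomial growth is necessary in Corollary~\ref{cor:fermi}. For the Fermi sea $|k_1|\le L/4$ and the half torus $X=\{x_1<L/2\}$, the number variance $v=\|1_XP1_{X^c}\|_2^2$ is at least $cL^{d-1}\log L$ (compare~\cite{Wolf,GK}). Every squared Schmidt coefficient is at most $e^{-v}$, and a PEPS has Schmidt rank at most $D^{2L^{d-1}}$ across this cut. So $D(\Psi_P,\frac12)\ge L^{c'}$ for large $L$.

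\smallskip
Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:cor} derives the corollaries. An elementary routing lemma is proved in the appendix.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We will prepare the state exactly, by a circuit in which every wire carries little entropy and every edge carries few wires. Truncating the wires then gives the PEPS. Constants in this section depend only on $d$, $m$ and $p$. The singular values in~\eqref{eq:far} are at most one, so we may increase $p$ and assume that
\[
2-1/d\le p<2,\qquad \alpha:=p/2\ge1-\tfrac1{2d}.
\]

\subsubsection*{Reduction to a unitary matrix}

Let $\cK=\cH\oplus\cH$, with both summands placed on the same sites. For a unitary $A$ on $\cH$, let $\Phi_A$ be the Slater determinant that fills $\{(f,Af):f\in\cH\}$.

\begin{prop}\label{prop}
If $A$ and $A^*$ both satisfy~\eqref{eq:far}, then $D(\Phi_A,\eps)\le L^{Cs}\eps^{-C}$.
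\end{prop}

To deduce the theorem, take $A=2P-1$. The on-site unitary $(f,f')\mapsto(f+f',f-f')/\sqrt2$ turns $\Phi_A$ into $\Psi_P\otimes\Psi_{1-P}$. For any unit vectors $\Psi,\Psi'$ of definite parity,
\begin{equation}\label{eq:factor}
D(\Psi,\eps)\le D(\Psi\otimes\Psi',\eps).
\end{equation}
Indeed, expand $\Psi'=\sum_\omega c_\omega|\omega\rangle$ in the occupation basis, and write the error of a PEPS for $\Psi\otimes\Psi'$ as $\sum_\omega e_\omega\otimes|\omega\rangle$. Some $\omega$ has $c_\omega\ne0$ and $\|e_\omega\|\le\eps|c_\omega|$. Contract each site with its part of $\langle\omega|$, and divide by $c_\omega$.

In proving the proposition we may take $L=2^J$, provided that we allow sites without orbitals and use~\eqref{eq:far} only when $X$ is a cube of side $R$ and $\dist(X,Y)\ge4R$. To see this, let $N\in[L,2L)$ be a power of two. Map the grid of side $N$ onto $\Lambda$ by $t\mapsto\lfloor tL/N\rfloor$ in each coordinate, and put the orbitals of each site on one of its preimages. This map sends such pairs $X,Y$ to $R$-separated pairs. It sends each edge to an edge or a site, and at most $2^{d-1}$ edges to any one edge.

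\subsubsection*{Low rank corrections at every scale}

Let $\cD_j$ be the partition of $\Lambda$ into dyadic cubes of side $2^j$, which we call \emph{cells of level $j$}. Put $w_j=s(2^{j(d-1)}+\log L)$. Let $P_0$ be the projection onto the first summand of $\cK$. Its Slater determinant $\Psi_{P_0}$ is a product state, which we call the \emph{reference state}. For $S\subset\Lambda$, define
\[
T_S=\begin{pmatrix}0&-1_SA^*\\ A1_S&0\end{pmatrix},\qquad U_S=\exp(\tfrac\pi4T_S),\qquad U=U_\Lambda .
\]
For disjoint $S,S'$ we have $T_ST_{S'}=0$, and so $U_{S\cup S'}=U_SU_{S'}$. Also $U=(1+T_\Lambda)/\sqrt2$, so that $\Phi_A=\Gamma(U)\Psi_{P_0}$.

\begin{lemma}\label{lem:scales}
To each partition $\cF$ of $\Lambda$ into cells of levels $j$ and $j+1$ one can assign a unitary $W_\cF$ on $\cK$, depending only on $\cF$, with the following properties.
\begin{enumerate}
\item[(a)] $W_{\cD_J}=U$, and $W_{\cD_0}$ is a circuit of bounded depth and range.
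\item[(b)] $\|(W_\cF-U)1_X\|_p^p\le Cw_j$ for every $X\in\cD_j$.
\item[(c)] If $\cF'$ is obtained from $\cF$ by splitting a cell $I$ of level $j+1$ into its children, then $W_{\cF'}^*W_\cF$ acts as the identity outside distance $C2^j$ of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a cell $I$ of level $i$, let $I^+$ be the set of sites at distance less than $4\cdot2^i$ from $I$, and let $G_I=\exp(\frac\pi4\,1_{I^+}T_I1_{I^+})$. Duhamel's formula gives
\begin{equation}\label{eq:gate}
\|G_I-U_I\|_p\le\tfrac\pi2\|(1-1_{I^+})A1_I\|_p\le2w_i^{1/p}.
\end{equation}
Color the cells of each level with $O(1)$ colors, so that the sets $I^+$ of one color are disjoint. Let $W_\cF$ be the product of the $G_I$ for $I\in\cF$, ordered by level and then by color. This circuit has bounded depth, and its gates have range $O(2^j)$. Part (a) is immediate.

For (b), let $S$ be the union of the cells of $\cF$ within distance $C_12^j$ of $X$, and let $W'$ be the ordered product of their gates. For a large enough constant $C_1$, $S$ contains $X^+$, and the other gates lie outside the causal cone of $X$. Hence
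\[
(W_\cF-U)1_X=(W'-U_S)1_X+U_S(1-U_{S^c})1_X .
\]
The first term is bounded by $O(1)$ applications of~\eqref{eq:gate}. The second has $p$-norm at most $\|T_{S^c}1_X\|_p=\|1_XA1_{S^c}\|_p\le w_j^{1/p}$.

For (c), delete $G_I$ and insert the gates of the children, one at a time. Each step multiplies the circuit on the right by a conjugate of a single gate or its inverse. The conjugating circuit has bounded depth, so each factor is supported within distance $O(2^j)$ of $I$.
\end{proof}

Let $V=W_\cF^*U$ and $P_\cF=VP_0V^*$. We have $P_\cF-P_0=VP_0(V^*-1)+(V-1)P_0$ and $V^*-1=-V^*(V-1)$. Part (b) therefore gives
\begin{equation}\label{eq:state}
\|(P_\cF-P_0)1_X\|_p^p\le Cw_j\qquad(X\in\cD_j).
\end{equation}
The move in (c) changes the state by $\Gamma(g)$, where $g=W_{\cF'}^*W_\cF$. This gate is supported on $O(1)$ cells of level $j$, so (b) also gives
\begin{equation}\label{eq:move}
\|g-1\|_p^p\le Cw_j .
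\end{equation}

\subsubsection*{Bundles of modes and their truncation}

Let $\cK_X=1_X\cK$. A \emph{frame} of $\cK_X$ is an orthonormal basis in which every vector lies in the range or in the kernel of $P_0$. A mode of the frame is \emph{excited} if its occupation differs from that in the reference state. In the state $\Psi_{P'}$, the mode $e_a$ is excited with probability
\[
\mu_a=\|(P'-P_0)e_a\|^2 .
\]
A \emph{bundle} is a subset of a frame, and its \emph{weight} is $\sum_a\mu_a^\alpha$. The operator $1_X(P'-P_0)^21_X$ commutes with $P_0$. It thus has a frame of eigenvectors, the \emph{eigenframe}, whose total weight is $\|(P'-P_0)1_X\|_p^p$.

The next lemma is a form of the truncation estimate of~\cite{VC}.

\begin{lemma}\label{lem:trunc}
If a bundle has weight at most $w$ and $0<\delta\le\frac12$, then some set of at most $e^{Cw}\delta^{-C}$ occupation patterns has probability at least $1-\delta^2$.
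\end{lemma}

\begin{proof}
Consider first the modes in the kernel of $P_0$. The probability that all modes in a set $S$ are excited is a principal minor of $P'$. By Hadamard's inequality it is at most $\mu^S:=\prod_{a\in S}\mu_a$. Keep the patterns with $\mu^S\ge\tau$. Since $\sum_S(\mu^S)^\alpha\le e^w$, we keep at most $e^w\tau^{-\alpha}$ patterns and lose probability at most $e^w\tau^{1-\alpha}$. Choose $\tau^{1-\alpha}=e^{-w}\delta^2/2$. Treat the modes in the range of $P_0$ in the same way, using $1-P'$.
\end{proof}

Put $K=s\log L$, and call a bundle \emph{light} if its weight is $O(K)$. Our circuits consist of operations performed at single sites. An operation may apply a number-conserving Gaussian unitary to the bundles at that site, add modes in their reference state, or remove modes that are in their reference state. Between operations, bundles travel along \emph{wires}, which are paths in the grid. The \emph{congestion} is the largest number of wires through one edge.

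It suffices to prepare $\Phi_A$ exactly by a circuit with congestion $O(1)$ and $n=L^{O(1)}$ wires, each carrying a bundle that is light at the time it travels. Indeed, insert on each wire the projection onto the patterns of Lemma~\ref{lem:trunc}, with $\delta=\eps/n$. All operations and projections are contractions, and each projection changes the exact intermediate state by at most $\delta$. By telescoping, the output changes by at most $\eps$. The truncated circuit is a PEPS of bond dimension $e^{O(K)}(n/\eps)^{O(1)}$, as required.

For a power of two $r$, an \emph{$r$-register} is a frame divided into $r^{d-1}$ light bundles, placed one per site on the bottom face of a cube of side $r$. A frame of weight $O(Kr^{d-1})$ can be divided in this way by a greedy rule, because each mode has weight at most one. We move registers by means of the following lemma, which is proved in the appendix.

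\begin{lemma}\label{lem:route}
\begin{enumerate}
\item[(a)] Let $Q$ be a cube of side $r$, and $Q'$ a cube of side at most $r$ at distance $O(r)$. Let $\phi$ map the bottom face of $Q$ to that of $Q'$ coordinate by coordinate, with fibers of bounded size. Then wires joining every $u$ to $\phi(u)$ can be drawn with congestion $O(1)$ within distance $O(r)$ of $Q$, and inside $Q$ if $Q'\subset Q$.
\item[(b)] Consider a grid whose side is a power of two. Let $\kappa$ be a power of two not exceeding that side, and let $\kappa_j=\min(2^j,\kappa)$. Suppose a circuit is arranged in layers $j=0,1,\dots$, where the sites of layer $j$ are the dyadic blocks of side $\kappa_j$. Suppose that each layer has congestion $O(1)$, and that each block is joined by $O(1)$ wires to the block of the next layer containing it. If at most $\kappa^{d-1}$ layers have $\kappa_j=\kappa$, then the circuit can be drawn on the grid with congestion $O(1)$, leaving layer $0$ in place.
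\end{enumerate}
\end{lemma}

\subsubsection*{Gates that preserve the reference state}

\begin{lemma}\label{lem:dilute}
Let $u$ be a unitary on $\cK_X$ that commutes with $P_0$. Suppose we are given an $r$-register of $\cK_X$ for the current state, and another on the same cube for the state after $\Gamma(u)$. Then a circuit inside the cube applies $\Gamma(u)$ and turns the first register into the second. It has congestion $O(1)$ and $O(r^d)$ wires, all of them light.
\end{lemma}

\begin{proof}
Let $b=4^{d-1}$ and $B=b^d$, and fix a $B\times B$ unitary $F$ whose first column is constant. To \emph{split} $\cK_X$, adjoin $B-1$ copies of it in the reference state and apply $1\otimes F$ on $\cK_X\otimes\mathbb C^B$. In any frame this acts on each mode separately, so it can be done bundle by bundle. After splitting, each copy of $e_a$ is excited with probability $\mu_a/B$.

The operator $u\otimes1$ commutes with $1\otimes F$ and fixes the reference state up to a phase. We may therefore apply $\Gamma(u)$ by splitting, applying $\Gamma(u)$ to every copy, and undoing the splitting. The adjoined modes return to their reference state and are removed. We iterate this identity.

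At depth $t$ there are $B^t$ copies, one for each dyadic subcube of side $r/b^t$. We draw depth $t$ on the layer of blocks of side $2^t$, in which each subcube is $r_t=r/(2b)^t$ blocks wide. Each copy is held as $r_t^{d-1}$ bundles on the bottom face of its subcube.

If $r_t\ge2b$, split every bundle. For each of the $B$ smaller subcubes, send one copy of the bundle at position $x$ to position $2\lfloor x/2b\rfloor$ on the bottom face of that subcube, using Lemma~\ref{lem:route}(a). Pass it to the next layer, and merge the $(2b)^{d-1}$ bundles that arrive at the same block. Splitting and merging multiply the bound on the weight of a bundle by
\[
(2b)^{d-1}B^{-\alpha}=b^{\,d-1/2-d\alpha}\le1 .
\]
So the bundles are light, uniformly in $t$.

If $r_t<2b$, the copy consists of $O(1)$ bundles. Bring them to one site and apply $\Gamma(u)$ there, expressing the result in the output frame.

The return trip is the mirror image of this construction, built from the output register. The exact states on the return trip are the split versions of the output state, so the same estimate shows that its bundles are light. Every layer has congestion $O(1)$, and Lemma~\ref{lem:route}(b) with $\kappa=r$ draws all the layers in the cube. Depth $t$ uses $O(B^tr_t^{d-1})=O((r/2^t)^d)$ wires.
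\end{proof}

\subsubsection*{General gates}

The gates in~\eqref{eq:move} need not commute with $P_0$. The cosine--sine decomposition reduces them to gates that do, together with rotations of pairs of modes. However, the frame in which those rotations act might have large weight. We avoid this by inserting an auxiliary rotation.

\begin{lemma}\label{lem:general}
Lemma~\ref{lem:dilute} holds for any unitary $g$ on $\cK_X$ in place of $u$, provided that the current state $\Psi_{P'}$ satisfies
\[
\|(P'-P_0)1_X\|_p^p+\|g-1\|_p^p=O(Kr^{d-1}).
\]
\end{lemma}

\begin{proof}
For a unitary $v$ on $\cK_X$, put $M_v=v^*P_0v-P_0$. Call $v$ \emph{admissible} for $P'$ if
\[
\|M_v\|_p^p=O(Kr^{d-1})\qquad\text{and}\qquad\|(P'-P_0)f\|\le C\|M_vf\|\quad\text{for all }f\in\cK_X .
\]

We first show how to apply an admissible $v$. The range and kernel of $P_0$ in $\cK_X$ have equal dimension. By the cosine--sine decomposition~\cite[\S VII.1]{Bhatia}, there is a frame of pairs $(e_k,e_k')$, with one vector from each, such that $v=u\sigma$. Here $u$ commutes with $P_0$, and $\sigma$ rotates the plane of the $k$-th pair by an angle $\theta_k\in[0,\pi/2]$. On that plane, $M_v^2=\sin^2\theta_k$. So each mode of the pair has excitation probability $O(\sin^2\theta_k)$. This remains true after $\sigma$ is applied, since
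\[
\sigma P'\sigma^*-P_0=\sigma(P'-P_0-M_v)\sigma^* .
\]
As $\sum_k\sin^p\theta_k=O(Kr^{d-1})$, we can divide the pairs into $r^{d-1}$ bundles that are light both before and after $\sigma$. Change to this register by Lemma~\ref{lem:dilute}, apply $\sigma$ within each bundle, and apply $u$ by Lemma~\ref{lem:dilute}. The output register may be chosen freely. The eigenframe always supplies one, by the last display.

Now write $g=e^{iH}$, with $\|H\|\le\pi$ and $\|H\|_p\le\frac\pi2\|g-1\|_p$. We apply $g_1=e^{iH/7}$ seven times. Each application increases $\|(P'-P_0)1_X\|_p$ by at most $2\|H\|_p$, so it is enough to treat one of them. On $\cK_X$, let
\[
\Omega=1_X(P'-P_0)^21_X+P_0H^2P_0+(1-P_0)H^2(1-P_0).
\]
Then $\Omega$ commutes with $P_0$, $\|\Omega\|\le11$, and $\|\Omega^{1/2}\|_p\le\|(P'-P_0)1_X\|_p+2\|H\|_p$. Choose a frame of eigenvectors of $\Omega$ and pair the two kinds of modes arbitrarily. Let $v_1$ rotate each pair by the angle $\theta_k$ for which $11\sin^2\theta_k$ is the larger of its two eigenvalues. Then $M_{v_1}^2\ge\Omega/11$ and $\|M_{v_1}\|_p^p=O(Kr^{d-1})$. Thus $v_1$ is admissible for $P'$.

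It remains to check that $v_2=g_1v_1^*$ is admissible for $P''=v_1P'v_1^*$. We have $M_{g_1}=g_1^*[P_0,g_1-1]$ and $\|(g_1-1)f\|\le\|Hf\|/7$. Hence
\[
\|M_{g_1}f\|^2\le\tfrac1{49}\bigl(\|HP_0f\|^2+\|H(1-P_0)f\|^2\bigr)\le\tfrac{11}{49}\|M_{v_1}f\|^2\le\tfrac14\|M_{v_1}f\|^2 .
\]
It follows that $\|(M_{g_1}-M_{v_1})f\|$ lies between $\frac12\|M_{v_1}f\|$ and $\frac32\|M_{v_1}f\|$. Both admissibility conditions now follow from
\[
M_{v_2}=v_1(M_{g_1}-M_{v_1})v_1^*,\qquad P''-P_0=v_1(P'-P_0-M_{v_1})v_1^* . \qedhere
\]
\end{proof}

\subsubsection*{Assembling the circuit}

Let $\kappa$ be the least power of two with $\kappa^{d-1}\ge J+1$. Then $\kappa\le L$ and $\kappa^{d-1}=O(\log L)$. We draw level $j$ on the layer of blocks of side $\kappa_j=\min(2^j,\kappa)$. In this layer a cell of level $j$ is a cube of side $r_j=2^j/\kappa_j$, and
\[
w_j=O(Kr_j^{d-1}).
\]
By~\eqref{eq:state}, in every state $\Psi_{P_\cF}$ the eigenframe of a cell of level $j$ can be held as an $r_j$-register on its own cube. We restore this arrangement after every move, so the constants do not accumulate. We begin at level $J$, where $P_{\cD_J}=P_0$ and the register is in the reference state.

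For $j=J-1,\dots,0$, we do the following.
\begin{enumerate}
\item Pass the register of each cell of level $j+1$ down to layer $j$. Move it onto the face of one child, merging at most $2^{d-1}$ bundles at each site. Use Lemma~\ref{lem:dilute} with $u=1$ to convert it to the union of the registers of the children. Send these to their own cubes.
\item Go from $\cD_{j+1}$ to $\cD_j$ by splitting one cell at a time. For each move, bring the $O(1)$ registers on which its gate acts to one of their cubes and merge them. Apply the gate by Lemma~\ref{lem:general}, whose hypothesis holds by~\eqref{eq:state} and~\eqref{eq:move}. Take the output to be the union of the new registers of these cells, and send them back. The reduced states of all other cells are unchanged.
\end{enumerate}
Lemma~\ref{lem:route}(a) draws each transfer with congestion $O(1)$. Only $O(1)$ moves take place near any cell, so layer $j$ has congestion $O(1)$.

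At the end the state is $\Psi_{P_{\cD_0}}$, and the modes of each site are at that site. Applying the circuit $\Gamma(W_{\cD_0})$, of bounded depth and range, produces $\Phi_A$. There are $J+1\le\kappa^{d-1}$ layers, so Lemma~\ref{lem:route}(b) draws the whole circuit on $\Lambda$ with congestion $O(1)$. It has $O(L^d\log L)$ wires, all light. This proves Proposition~\ref{prop} and Theorem~\ref{thm:main}. \qed

\section{Proofs of Corollaries}\label{sec:cor}

\subsection{Proof of Corollary~\ref{cor:area}}

Suppose first that $\Psi=\Psi_P$, and let $\nu_k$ be the eigenvalues of $1_XP1_X$. Then
\[
S_\alpha(X)=\frac1{1-\alpha}\sum_k\log\bigl(\nu_k^\alpha+(1-\nu_k)^\alpha\bigr),\qquad
\|1_XP1_{X^c}\|_{2\alpha}^{2\alpha}=\sum_k\bigl(\nu_k(1-\nu_k)\bigr)^\alpha .
\]
For $\nu\le\frac12$ we have $\nu^\alpha+(1-\nu)^\alpha\ge1+(1-2^{\alpha-1})\nu^\alpha$. So the second sum is at most $C_\alpha S_\alpha(X)$, and Theorem~\ref{thm:main} applies with $p=2\alpha$.

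For a general Gaussian state, take two copies with Majorana operators $\gamma_a$ and $\gamma_a'$, and put $c_a=(\gamma_a+i\gamma_a')/2$. This is an on-site change of variables, and $\langle c_ac_b\rangle=0$. Hence $\Psi\otimes\Psi$ is a Slater determinant in the modes $c_a$, with entropies $2S_\alpha(X)$. Apply the first case and then~\eqref{eq:factor}. \qed

\subsection{Proof of Corollary~\ref{cor:fermi}}

We use the following fact about Sylvester equations~\cite[\S VII.2]{Bhatia}. If $Z,Z'$ are normal matrices whose spectra are at distance $\delta>0$, then $\|M\|_p\le C\delta^{-1}\|ZM-MZ'\|_p$ for all $p\ge1$, with an absolute constant $C$.

Let $p=2-1/d$, and let $X,Y$ be $R$-separated. Partition $Y$ into sets $Y'$, indexed by $T=R,2R,4R,\dots$ and by an axis $i$, as follows. The sites of $Y'$ are at distance in $[T,2T)$ from $X$, and at distance at least $T$ from $X$ in coordinate $i$. Let $q=\max(1,\lfloor L/6T\rfloor)$, and let $Z$ be multiplication by $e^{2\pi\sqrt{-1}\,qx_i/L}$.

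For $x\in X$ and $y\in Y'$, the circular distance between $x_i$ and $y_i$ lies in $[T,\min(3T,L/2)]$. The corresponding values of $Z$ therefore differ by an angle in $[\pi/6,\pi]$. With $E=ZPZ^*-P$, we have $ZP-PZ=EZ$, and so
\[
\|1_XP1_{Y'}\|_p\le C\|1_XE1_{Y'}\|_p .
\]
The matrix $E$ is translation invariant. Its symbol has norm at most one and mean trace norm at most $q\cV/L\le\cV/T$. Expanding in plane waves gives
\[
\|1_XE1_{Y'}\|_1\le\frac{\cV}T\sqrt{|X||Y'|},\qquad\|1_XE\|_2^2\le\frac{\cV}T|X| .
\]
By H\"older's inequality, $\|\cdot\|_p^p\le\|\cdot\|_1^{2-p}\|\cdot\|_2^{2p-2}$. Since $|X|\le R^d$ and $|Y'|\le(5T)^d$, we obtain
\[
\|1_XP1_{Y'}\|_p^p\le C\cV R^{d-1}(R/T)^{1/2}.
\]
Summing the $p$-norms over $T$ and $i$ proves~\eqref{eq:far} with $s=C(1+\cV)$.

For a fixed Hamiltonian of finite range, the entries of $\widehat P$ are bounded semialgebraic functions of the sines and cosines of the momenta. By uniform finiteness in semialgebraic families~\cite{vdD}, their real and imaginary parts have a bounded number of monotone pieces along every coordinate line. So $\cV$ is bounded independently of $L$. \qed

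\subsection{Proof of Corollary~\ref{cor:anderson}}

Absorb $E$ into $V$. Almost surely $h$ is invertible. Write $G_\eta=(h-i\eta)^{-1}$. We use the generalized Minami estimate of Graf and Vaghi~\cite{GV}: for $\eta>0$, every principal minor of $\im G_\eta$ of order $n$ has expectation at most $(\pi\|\rho\|_\infty)^n$.

Let $X,Y$ be $R$-separated, so that $\varrho:=\rank[h,1_X]\le CR^{d-1}$. For $0\le a<b\le\infty$, put
\[
f_{a,b}=\frac1\pi\int_a^b(G_\eta+G_\eta^*)\,d\eta .
\]
Then $f_{0,\infty}=\sign h=1-2P$ and $\|f_{a,b}\|\le1$. For finite $b$, we also have $f_{a,b}^2\le b\,\im G_b$.

The identity $[1_X,G_\eta]=G_\eta[h,1_X]G_\eta$ shows that $1_XG_\eta1_Y$ has rank at most $\varrho$. Its norm is at most $1/\eta$. The same identity with $1_X$ replaced by $\max(0,1-\dist(\cdot,X)/R)$ bounds the norm by $2d/(R\eta^2)$. These statements also hold for $G_\eta^*$. Hence
\[
\|1_Xf_{1/R,\infty}1_Y\|_1\le C\varrho,\qquad\|1_Xf_{a,b}1_Y\|_1\le\varrho\log(b/a).
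\]

For $l\ge0$, let $t_l=\exp(2^l-1)$, $b_l=1/(Rt_l)$ and $M_l=1_Xf_{b_{l+1},b_l}1_Y$. Then $\|M_l\|_1\le2^l\varrho$ and $t_lM_lM_l^*\le R^{-1}1_X(\im G_{b_l})1_X$. Expanding in principal minors,
\[
\mathbb E\det\bigl(1+R^{-1}1_X(\im G_{b_l})1_X\bigr)\le(1+\pi\|\rho\|_\infty/R)^{m|X|}\le e^{CR^{d-1}} .
\]
Apply Markov's inequality and a union bound over $X$, $R\le L$ and $l$. With probability at least $1-1/L$, all separated pairs satisfy
\[
\log\det(1+t_lM_lM_l^*)\le C(R^{d-1}+\log L+l)\qquad\text{for all }l\ge0 .
\]
Each singular value of $M_l$ above $t_l^{-1/4}$ contributes at least $2^l/4$ to the left side, and it is at most one. The remaining singular values contribute at most $t_l^{-1/8}\|M_l\|_1$ to $\|M_l\|_{3/2}^{3/2}$. Therefore
\[
\|M_l\|_{3/2}^{3/2}\le C2^{-l}(R^{d-1}+\log L+l).
\]
Summing the norms over $l$, and adding the term $f_{1/R,\infty}$, proves~\eqref{eq:far} with $p=3/2$ and $s=O(1)$. \qed

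\subsection{Proof of Corollary~\ref{cor:gap}}

We implement a rough rational approximation of $A=\sign h$ exactly, and apply Proposition~\ref{prop} to what remains. Put $\ell=\log(1/\Delta)$.

For $\phi$ as in Lemma~\ref{lem:adi}, with $k$ factors, let $\beta_k=(1+i\phi)/(1-i\phi)$. This function has modulus one on $\mathbb R$, and it has the form
\[
\beta_k(x)=i\prod_{l=1}^k\frac{x-\bar z_l}{x-z_l},\qquad z_l\notin\mathbb R .
\]
We have $|\beta_k-1|\le2|\phi|$, $|\beta_k+1|\le2/|\phi|$ and $\phi(-x)=1/\phi(x)$. So for every $k\ge1$ the parameters can be chosen to give
\begin{equation}\label{eq:rat}
\|\beta_k(h)-A\|\le Ce^{-ck/\ell}.
\end{equation}

Let $X,Y$ be $R$-separated and $\varrho=\rank[h,1_X]\le CR^{d-1}$. The commutator of each factor of $\beta_k(h)$ with $1_X$ has rank at most $\varrho$. By~\eqref{eq:rat}, $[A,1_X]$ is therefore within $Ce^{-ck/\ell}$ of a matrix of rank at most $k\varrho$, for every $k$. Summing singular values gives $\|[A,1_X]\|_1\le C\ell\varrho$.

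Now fix $k=O(\ell\log\ell)$ so that the error in~\eqref{eq:rat} is at most $\ell^{-4}$, and let $A'=\beta_k(h)^*A$. Then $A'$ is unitary, $\|A'-1\|\le\ell^{-4}$, and
\[
\|[A',1_X]\|_1\le2k\varrho+C\ell\varrho\le C\ell^2\varrho .
\]
Take $p=2-1/d\ge3/2$. The blocks $1_XA'1_Y$ and $1_YA'1_X$ both satisfy $\|\cdot\|_p^p\le\ell^{-4(p-1)}C\ell^2\varrho\le C\varrho$. Proposition~\ref{prop} gives $D(\Phi_{A'},\eps)\le(L/\eps)^C$.

It remains to apply the unitary $\Gamma(1\oplus\beta_k(h))$, which takes $\Phi_{A'}$ to $\Phi_A$. If $M$ couples only equal or adjacent sites, then $\Gamma(M)$ is an exact network of bounded bond dimension. This is because its Grassmann kernel is $\prod_{a,b}(1+M_{ab}\bar\theta_a\theta_b)$, and each factor is a bond of dimension two. If $M$ is invertible, the same holds for $\Gamma(M^{-1})$. Indeed, $\det(M)\,\Gamma(M^{-1})$ is the conjugate of $\Gamma(M^{\mathsf T})$ by the particle--hole transformation, which is a product of on-site operators.

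Applying these facts to $h-\bar z_l$ and $h-z_l$ shows that $\Gamma(\beta_k(h))$ multiplies the bond dimension by $e^{O(k)}$. Being unitary, it does not change the error. Finally, $\Phi_A$ is on-site equivalent to $\Psi_P\otimes\Psi_{1-P}$, and we conclude by~\eqref{eq:factor}. \qed

\appendix
\section{Proof of Lemma~\ref{lem:route}}

(a) Index the bottom face of $Q$ by $u\in\{0,\dots,r-1\}^{d-1}$. The wire from $u$ first runs along axis $d$ to height $\sum_iu_i\bmod r$ in $Q$. It then corrects coordinates $1,\dots,d-1$ in this order, and finally runs along axis $d$ to $\phi(u)$.

The first and last segments lie on lines that determine $u$ up to $O(1)$ choices. The line containing the segment in direction $i<d$ determines $\phi_l(u_l)$ for $l<i$, the coordinates $u_l$ for $i<l<d$, and the sum of all the $u_l$ modulo $r$. It too determines $u$ up to $O(1)$ choices. Hence each line is used by $O(1)$ wires.

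(b) We represent each block by one of its sites, using the same offset throughout a layer. Wires within a layer follow the axis-parallel lines through these sites.

For $1<2^j<\kappa$, use the offset $(2^{j-1},\dots,2^{j-1})$. Join a block to the block containing it by correcting one coordinate at a time. When both layers are of this kind, the wires of layer $j$ and its links to layer $j+1$ use only lines whose fixed coordinates have $2$-adic valuation $j-1$ or $j$. Since $d\ge2$, each line has a fixed coordinate, so it serves at most two values of $j$. Layer $0$ with its links, and the last layer with $\kappa_j<\kappa$ with its links, add only $O(1)$ to the congestion.

For the layers with $\kappa_j=\kappa$, let $v_j$ run along a Hamiltonian path in the grid $\{0,\dots,\kappa-1\}^{d-1}$, and use the offset $(v_j,\sum_iv_{j,i}\bmod\kappa)$. Any $d-1$ of these coordinates determine $v_j$, so different layers use different lines. Consecutive offsets differ only in one coordinate $i<d$ and in coordinate $d$. A link from layer $j$ to layer $j+1$ can thus take one step along a line of layer $j$ in direction $i$, and then follow a line of layer $j+1$ in direction $d$, without leaving its block. The total congestion is $O(1)$. \qed

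\end{document}
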